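\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{rem}{Remark}

\newcommand{\SL}{{\rm SL}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\rk}{{\rm rk}\,}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title[Polynomial bounds for representations]{Polynomial bounds for representations of quadratic forms by quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be a positive definite integral lattice of rank $d$ and determinant $D$. Hsia, Kitaoka and Kneser showed that if $d \geq 2m+3$, then $\Lambda$ represents every locally represented lattice $T$ of rank $m$ whose minimum is large enough. We prove that $\min T \geq d^{C} D$ suffices when $d \geq (2+\delta)m + C$, where $C$ depends only on $\delta$. The exponent of $D$ is optimal, and a power of $d$ is necessary. We also show that, beyond a polynomial threshold, Siegel's average over the genus is an asymptotic formula for each individual lattice, uniformly in both ranks. The proof uses the circle method in an induction on the determinant.
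\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

After recalling the local-global principle for representations by an indefinite quadratic form $Q_0$, Einsiedler, Lindenstrauss, Mohammadi and Wieser make this comment (\cite{ELMW}, Section 1.2).
\begin{quote}
When $Q_{0}$ is positive definite, the problem has proven to be significantly harder.
\end{quote}

Let $\Lambda$ and $T$ be positive definite lattices of ranks $d$ and $m$. Assume that they are integral, meaning that their Gram matrices have integer entries. Let $D$ be the Gram determinant of $\Lambda$, and let $\min T$ be the least value of $\langle t,t \rangle$ for nonzero $t \in T$. A representation of $T$ by $\Lambda$ is an isometric embedding $T \to \Lambda$, and we write $r_{\Lambda}(T)$ for the number of these. We call $T$ locally represented if such an embedding exists over every $\Z_p$. For $\Lambda = \Z^d$, we are counting the ways to write a quadratic form as a sum of $d$ squares of integral linear forms.

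Let $\rho_{\Lambda}(T)$ be the average of $r_{\Lambda}(T)$ over the genus of $\Lambda$, each class being weighted by the reciprocal of its number of automorphisms. Siegel \cite{Siegel} evaluated $\rho_{\Lambda}(T)$ as a product of local densities. One would like to know how large $T$ must be before $r_{\Lambda}(T)$ is close to this average, or at least positive.

For $m = 1$ and fixed $d \geq 10$, Watson \cite{Watson} proved that locally represented integers $n \gg_d D$ are represented; see also \cite{HI,BD}. For general $m$, Hsia, Kitaoka and Kneser \cite{HKK} proved that a locally represented $T$ is represented if $d \geq 2m+3$ and $\min T \geq c(\Lambda)$, and Chan and Icaza \cite{CI} gave an effective version. Asymptotic formulas for fixed $\Lambda$ were found under various hypotheses in \cite{Rag,Kit,DH}. Ellenberg and Venkatesh \cite{EV} brought homogeneous dynamics to the problem. Following them, the authors of \cite{ELMW} obtained a local-global principle and an asymptotic formula for primitive representations when $d \geq m+3$ and $\min T \geq C(d) D^{A(d)}$, with $C(d)$ and $A(d)$ unspecified.

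Much less is known when the number of variables grows. For $\Lambda = \Z^d$ and $T = \langle n \rangle$, Rouse \cite{Rouse} found the best constant in Deligne's bound for $r_{\Lambda}(T) - \rho_{\Lambda}(T)$, assuming that $4 | d$ and that $d/4$ or $n$ is odd. His result shows that the main term takes over when $n$ has size about $d^2$. Sardari \cite{Sar} located the threshold for representing an integer by a random unimodular lattice. For growing $m$, it is known that a form with minimum at least $e^{c\sqrt{m}}$ is a sum of $O(m^2)$ squares \cite{BCIL,CI2}.

We show that the polynomial threshold seen in Rouse's theorem holds for every lattice $\Lambda$, and for $T$ of rank up to nearly $d/2$.

\begin{thm}
\label{main}
For every $\delta > 0$ there is an effectively computable $C$ with the following property. Suppose that $d \geq (2+\delta)m + C$, that $T$ is locally represented by $\Lambda$, and that
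\[
  \min T \geq d^{C} D.
\]
Then $T$ is represented by $\Lambda$.
\end{thm}

\begin{rem}
The exponent $1$ of $D$ cannot be lowered, and the exponent of $d$ must be at least $2$. Examples are given in Section~\ref{finalsec}.
\end{rem}

Our second result counts the representations. Let $D_0$ be the exponent of the group $\Lambda^{\vee}/\Lambda$, where $\Lambda^{\vee}$ is the dual lattice. It divides $D$.

\begin{thm}
\label{asymp}
For every $\delta > 0$ there is an effectively computable $C$ so that if $d \geq (2+\delta)m + C$ and $\min T \geq (dD_0)^{C}$, then
\[
  |r_{\Lambda}(T) - \rho_{\Lambda}(T)| \leq (\min T)^{-d/C} \rho_{\Lambda}(T).
\]
Under the same hypotheses,
\[
  |r_{\Lambda}(T) - \rho_{\Lambda}(T)| \leq (dD_0)^{Cd} (\min T)^{-\frac{d-3m-1}{4}} \rho_{\Lambda}(T).
\]
\end{thm}

\begin{rem}
Nothing is assumed about primitivity, the local structure of $\Lambda$, or the ratios of the successive minima of $T$. For $\Lambda = \Z^d$ and $T = \langle n \rangle$, the second bound is a relative error of $d^{O(d)} n^{1 - d/4}$. Rouse's theorem gives $d^{O(d)} \sigma_0(n) n^{1/2 - d/4}$ in the cases it covers, where $\sigma_0$ counts divisors.
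\end{rem}

It is classical that $\Z^d$ locally represents every integral lattice of rank at most $d-3$. Theorem~\ref{main}, applied with $\delta/2$, therefore has the following consequence.

\begin{cor}
For every $\delta > 0$ there is a $C$ so that each positive definite integral form in $m \geq C$ variables with minimum at least $m^{C}$ is a sum of $\lceil (2+\delta)m \rceil$ squares of integral linear forms.
\end{cor}

We now describe the proof. Rather than applying Fourier inversion to the whole Gram matrix, we build a representation one vector at a time. Let $T'$ be a hyperplane of $T$ of least determinant, and put $h = \det T/\det T'$. The extensions of a given representation of $T'$ are the vectors of norm $h$ in a coset of its orthogonal complement $K$. The circle method counts these accurately unless $K^{\vee}$ has too many sublattices of rank one or two with small determinant.

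We cannot exclude this for an individual $K$. However, such a sublattice of $K^{\vee}$ amounts to a representation of a lattice that contains $T'$ and has smaller determinant than $T$. Thus the error, summed over the representations of $T'$, is bounded by representation numbers of the kind we set out to estimate. The new lattices may have very short vectors, so the induction must cover all lattices. Its key statement, Proposition~\ref{induction}, bounds every primitive representation number by its expected size times a small power of a height function.

Several ingredients are borrowed. The height function is a variant of that of Eskin, Margulis and Mozes \cite{EMM}, and we use Weyl differencing of theta series in the manner of G\"otze \cite{Gotze}. Lemma~\ref{complement} expresses the theta decomposition of a Fourier-Jacobi coefficient \cite{EZ} in terms of discriminant forms \cite{Nik}. The device of subtracting an approximation to the local representations, used for Theorem~\ref{main}, goes back to \cite{HKK}.

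Section~\ref{prelim} fixes notation and recalls standard facts. Section~\ref{lemmas} contains four lemmas. The induction and the proofs of the theorems are in Section~\ref{mainsec}, and Section~\ref{finalsec} discusses how far the results could be improved.

\section{Background}
\label{prelim}

From now on a lattice is a free $\Z$-module of finite rank with a positive definite real inner product. It need not be integral. We call $Q(x) = \langle x,x \rangle$ the norm of $x$. For a lattice $N$ of rank $n$, let $\det N$ be the Gram determinant and let $\lambda_1(N) \leq \cdots \leq \lambda_n(N)$ be the successive minima of $Q$. Put
\[
  \lambda(N) = \lambda_n(N), \qquad h(N) = 1/\min N^{\vee}.
\]
The zero lattice has $\det N = 1$ and $h(N) = 0$. Minkowski's second theorem and the transference theorem of Banaszczyk (\cite{Ban}, Theorem 2.1) give
\begin{equation}
\label{mink}
  \det N \leq \prod_{i} \lambda_i(N) \leq n^n \det N, \qquad h(N) \leq \lambda(N) \leq n^2 h(N).
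\end{equation}
By Lemma 1.5 of \cite{Ban}, the vectors with $Q(x) > n$ contribute a proportion at most $(\sqrt{2\pi e}\, e^{-\pi})^n < 1/2$ of $\sum e^{-\pi Q(x)}$. Hence
\begin{equation}
\label{gauss}
  \sum_{x \in N} e^{-\pi Q(x)} \leq 2\, \# \{ x \in N : Q(x) \leq n \}.
\end{equation}
By the Hermite normal form, $N$ has at most $I^n$ overlattices of index $I$.

A sublattice $N' \subseteq N$ is primitive if $N/N'$ is torsion-free. We then identify $N/N'$ with the projection of $N$ orthogonal to $N'$. A nonzero element of $N^{\vee}$ either restricts nontrivially to $N'$ or lies in $(N/N')^{\vee}$, so
\begin{equation}
\label{hext}
  h(N) \leq \max(h(N'), h(N/N')).
\end{equation}
A \emph{minimal hyperplane} of $N$ is the kernel $N'$ of a shortest nonzero $\phi \in N^{\vee}$. It satisfies
\begin{equation}
\label{hyper}
  \det N = h(N) \det N', \qquad h(N') \leq \tfrac{4}{3} h(N).
\end{equation}
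The inequality holds because each element of $N'^{\vee}$ lifts to an element of $N^{\vee}$ whose component along $\phi$ has norm at most $Q(\phi)/4$.

\subsection*{Discriminant forms}
Let $K$ be an even lattice of rank $k$, so $Q(K) \subseteq 2\Z$. Its discriminant form is the group $A_K = K^{\vee}/K$, of order $\det K$, together with $Q$ modulo $2\Z$. The inner product modulo $\Z$ is a perfect pairing on $A_K$. Let $\ell(K)$ be the least number of generators of $A_K$, let $A_K[c]$ be the $c$-torsion subgroup, and put
\[
  \iota_K(c) = c^{k}/|A_K[c]|.
\]
This is the size of the image of the Gram matrix acting on $(\Z/c\Z)^k$. It is at least $c^k/\det K$ and at least $c^{k - \ell(K)}$, and it does not increase when $K$ is replaced by a sublattice. Deleting a row or a column of a matrix divides the size of its image by at most $c$. So if $K_0 \subseteq K$ is primitive of corank $j$, then
\begin{equation}
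\label{iota}
  \iota_{K_0}(c) \geq c^{-2j} \iota_K(c).
\end{equation}

Write $A = A_K$. An \emph{$A$-marked lattice} is a lattice $N$ with a homomorphism $\gamma : N \to A$ such that $Q(t) \equiv Q(\gamma t) \pmod{2\Z}$ for all $t$. This implies $\langle t,t' \rangle \equiv \langle \gamma t, \gamma t' \rangle \pmod{\Z}$. Sublattices carry the restricted marking. A representation of a marked lattice is an isometric embedding $X : N \to K^{\vee}$ that lifts $\gamma$. It is primitive if $X(N)$ is primitive in $K^{\vee}$. Let $R_K(N)$ and $R_K^*(N)$ count the representations and the primitive representations. Saturating the image of $X$ gives
\begin{equation}
\label{saturate}
  R_K(N) = \sum_{\tilde{N}} R_K^*(\tilde{N}),
\end{equation}
where $\tilde{N}$ runs over overlattices of finite index equipped with a marking that extends $\gamma$.

\subsection*{Theta series and Eisenstein series}
Assume that $k \geq 7$. For a coset $s \in A$ and $z = \xi + iy$ with $y > 0$, let
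\[
  \theta_{K,s}(z) = \sum_{x \in s} e^{\pi i Q(x) z}.
\]
The functions $f_s = \theta_{K,s}$ satisfy
\begin{equation}
\label{weil}
\begin{split}
  f_s(z+1) &= e^{\pi i Q(s)} f_s(z),\\
  f_s(-1/z) &= (-iz)^{k/2} |A|^{-1/2} \sum_{s' \in A} e^{-2\pi i \langle s,s' \rangle} f_{s'}(z).
\end{split}
\end{equation}
For a reduced fraction $a/c$ with $c \geq 1$, define
\[
  G_s(a/c) = c^{-k} \sum_{x \in s \bmod cK} e^{\pi i a Q(x)/c}, \qquad
  g_{s,a/c}(z) = \frac{|A|^{-1/2} G_s(a/c)}{(-i(z - a/c))^{k/2}}.
\]
Squaring and differencing shows that $|G_s(a/c)| \leq \iota_K(c)^{-1/2}$. Poisson summation over each coset of $cK$ gives
\begin{equation}
\label{poisson}
  |\theta_{K,s}(z) - g_{s,a/c}(z)| \leq \frac{y^{-k/2}}{|A|^{1/2}} \sum_{0 \ne w \in K^{\vee}} \exp\left(-\frac{\pi y Q(w)}{|cz-a|^2}\right).
\end{equation}
So $(g_{s,a/c})_s$ is the leading term of $(\theta_{K,s})_s$ at the cusp $a/c$. It is therefore the transform, under the rules \eqref{weil}, of the constant term $(\mathbf{1}_{s=0})_s$ at $\infty$. In particular, \emph{$g_{s,a/c}$ depends on $K$ only through its rank and its discriminant form.}

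The sum of these transforms is the Eisenstein series (see \cite{BK})
\[
  E_s(z) = \mathbf{1}_{s=0} + \sum_{a/c \in \Q} g_{s,a/c}(z) = \mathbf{1}_{s=0} + \sum_{u > 0} e(s,u) e^{\pi i u z},
\]
which also satisfies \eqref{weil}. Here and below, a coefficient indexed by $(s,u)$ is zero unless $u \equiv Q(s) \pmod{2\Z}$. Put $\omega_k = 2\pi^{k/2}/\Gamma(k/2)$, so that $k^{-k/2} \leq \omega_k \ll 1$. For $u \equiv Q(s)$, the Lipschitz summation formula gives
\[
  e(s,u) = \frac{\omega_k u^{k/2-1}}{|A|^{1/2}} \mathfrak{S}(s,u), \qquad
  \mathfrak{S}(s,u) = \sum_{a/c \in \Q/\Z} G_s(a/c) e^{-\pi i a u/c}.
\]
We have $|\mathfrak{S}(s,u) - 1| \leq Z(K) - 1$, where
\[
  Z(K) = \sum_{c=1}^{\infty} c^2 \iota_K(c)^{-1/2}.
\]

For any system of coefficients $b(s,u)$, define the finite sum
\begin{equation}
\label{mobius}
  b^*(s,u) = \sum_{j \geq 1} \mu(j) \sum_{js' = s} b(s', u/j^2).
\end{equation}
The same formula without $\mu(j)$ recovers $b$ from $b^*$. If $b(s,u)$ counts the vectors of norm $u$ in $s$, then $b^*(s,u)$ counts those that are primitive in $K^{\vee}$. The inner sum in \eqref{mobius} has at most $j^k/\iota_K(j)$ terms. Hence, for $u \equiv Q(s)$,
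\begin{equation}
\label{sigma}
  e^*(s,u) = \frac{\omega_k u^{k/2-1}}{|A|^{1/2}} \sigma(s,u), \qquad |\sigma(s,u) - 1| \leq Z(K)^2 - 1.
\end{equation}

\section{Preliminary results}
\label{lemmas}

Fix $0 < \epsilon \leq 1/10$. In this section and the next, implied constants are effective and depend only on $\epsilon$. We assume that $d$ is sufficiently large in terms of $\epsilon$, and that
\begin{equation}
\label{standing}
  m + 1 \leq (\tfrac{1}{2} - \epsilon) d.
\end{equation}
We put $\eta = \epsilon d/8$.

The first lemma says that the orthogonal complements of all primitive representations of a marked lattice have the same discriminant form.

\begin{lem}
\label{complement}
Let $L$ be an even lattice, and let $(N',\gamma)$ be an $A_L$-marked lattice with $R_L^*(N') > 0$. For a primitive representation $X'$ of $N'$, put $K(X') = L \cap X'(N')^{\perp}$.
\begin{enumerate}
\item There is a discriminant form $A$ of order $\det L \cdot \det N'$ such that each $X'$ determines an isometry $A_{K(X')} \cong A$.
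\item For each $A$-marked lattice $S$ there is an $A_L$-marked lattice $N_S$ containing $N'$ primitively, with $N_S/N' = S$ and
\[
  R_L^*(N_S) = \sum_{X'} R_{K(X')}^*(S).
\]
Every marked lattice containing $N'$ primitively is of this form.
\end{enumerate}
The constructions of $A$ and $N_S$ depend on $L$ only through $A_L$.
\end{lem}
\begin{proof}
Let $\Gamma$ be the group of pairs $(g,y) \in A_L \times (N' \otimes \R)$ with $\langle y,t \rangle \equiv \langle g, \gamma t \rangle \pmod{\Z}$ for all $t \in N'$. Let $A$ be its quotient by the pairs $(\gamma t, t)$, with the form $Q(g) - Q(y)$.

Fix $X'$ and put $K = K(X')$. Write $w \in L^{\vee}$ as $X' y(w) + \pi(w)$ with $\pi(w) \in K \otimes \R$. Since $X'$ is primitive, we have $y(L) = N'^{\vee}$, and $\pi$ identifies $L^{\vee}/X'(N')$ with $K^{\vee}$. In particular, $\det K = \det L \cdot \det N'$. The map $w \mapsto (w + L, y(w))$ sends $L^{\vee}$ onto $\Gamma$, has kernel $K$, and sends $X't$ to $(\gamma t,t)$. It therefore induces an isomorphism $K^{\vee}/K \to A$. This is an isometry because $Q(\pi(w)) = Q(w) - Q(y(w))$.

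For (2), let $N_S$ consist of the triples $(g,y,x) \in \Gamma \times S$ for which the class of $(g,y)$ in $A$ is the marking of $x$. Give it the norm $Q(y) + Q(x)$ and the marking $g$. This is a marked lattice, it contains $N'$ as the triples $(\gamma t,t,0)$, and the quotient is $S$. By the preceding paragraph, the formula
\[
  X(g,y,x) = X'y + X''x
\]
is a bijection between representations $X'' : S \to K^{\vee}$ and representations $X$ of $N_S$ extending $X'$. It respects primitivity because $L^{\vee}/X(N_S) \cong K^{\vee}/X''(S)$. A primitive representation of $N_S$ restricts to a primitive representation of $N'$, so the formula follows. Finally, suppose that a marked lattice $(N,\gamma)$ contains $N'$ primitively. Mark $S = N/N'$ by sending $t$ to the class of $(\gamma t, y)$, where $y$ is the projection of $t$ to $N' \otimes \R$. Then $N \cong N_S$.
\end{proof}

Next we introduce the height function. Given $B \geq 1$, let
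\[
  \alpha(N) = \max_{N_1 \subseteq N} \frac{B^{\rk N_1}}{\det N_1},
\]
where $N_1$ runs over all sublattices, including zero.

\begin{lem}
\label{height}
Let $N'$ be a proper primitive sublattice of $N$.
\begin{enumerate}
\item We have $\alpha(N') \max(1, B/\lambda(N)) \leq \alpha(N) \leq \alpha(N') \alpha(N/N')$.
\item If $T \subseteq N$ has finite index $I$ and $\min T \geq B \cdot \rk T$, then $\alpha(N) \leq I^2$.
\end{enumerate}
\end{lem}
\begin{proof}
There is a vector of norm at most $\lambda(N)$ in $N \setminus N'$. Adjoining it to a sublattice of $N'$ multiplies the determinant by at most $\lambda(N)$, which gives the lower bound in (1). For the upper bound, note that $\det N_1$ is at least the product of the determinants of $N_1 \cap N'$ and of the image of $N_1$ in $N/N'$. In (2), we have $\alpha(T) = 1$ by \eqref{mink}, and $N_1 \cap T$ has index at most $I$ in $N_1$.
\end{proof}

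The third lemma bounds all coefficients of a cusp form in terms of the first few. It is a vector-valued counterpart of a theorem of Jenkins and Rouse \cite{JR}, with Hecke's exponent in place of Deligne's. We need it only for the second bound in Theorem~\ref{asymp}.

\begin{lem}
\label{hecke}
Suppose that the holomorphic functions $f_s = \sum_{u > 0} a(s,u) e^{\pi i u z}$ satisfy \eqref{weil}, and that $|a(s,u)| \leq u^{k/4}$ for all $s$ and all $u \leq 2k$. Then $|a(s,u)| \leq 2k |A|^{1/2} u^{k/4}$ for all $s$ and $u$.
\end{lem}
\begin{proof}
Let $\|f\|^2 = \sum_s |f_s|^2$. The matrices in \eqref{weil} are unitary, so $y^{k/4} \|f(z)\|$ is invariant under $\SL_2(\Z)$. It attains its maximum $\mathcal{M}$ at a point $z$ with $y \geq \sqrt{3}/2$. Put $t = k/(4\pi e)$, so that $x^{k/4} e^{-\pi x} \leq t^{k/4}$ for $x > 0$. Parseval's identity at height $k/(4\pi x)$ gives
\begin{equation}
\label{parseval}
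  \sum_{s} \sum_{u \leq x} |a(s,u)|^2 \leq \mathcal{M}^2 (x/t)^{k/2}.
\end{equation}
Let $f^{(j)}$ collect the terms with $2j < u \leq 2j+2$, of which there is one for each $s$. For $j < k$, the hypothesis gives $y^{k/4} \|f^{(j)}(z)\| \leq |A|^{1/2} t^{k/4}$. For $j \geq k$, we use \eqref{parseval} and $(x/t)^{k/4} \leq 2^{k/2} e^{\pi x/4}$ to get
\[
  y^{k/4} \|f^{(j)}(z)\| \leq \mathcal{M} \left(\frac{4jy}{t}\right)^{k/4} e^{-2\pi j y} \leq 2^{k/2} e^{-2j} \mathcal{M}.
\]
These last terms sum to less than $\mathcal{M}/2$. Thus $\mathcal{M} \leq 2k |A|^{1/2} t^{k/4}$, and \eqref{parseval} gives the result.
\end{proof}

The last lemma lets us handle lattices with arbitrary local structure.

\begin{lem}
\label{sublattice}
Let $\Lambda$ be an integral lattice of rank $d$ with $\lambda(\Lambda) \leq P_0$. There is a positive integer $q \leq P_0^{16/\epsilon}$ such that, after the inner product is divided by $q$, there is an even lattice $M$ with $2q\Lambda \subseteq M \subseteq \Lambda$ and $\ell(M) \leq \eta$.
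\end{lem}
\begin{proof}
Let $q_1 | q_2 | \cdots | q_d$ be the elementary divisors of the Gram matrix. Put $t = \lfloor \eta/2 \rfloor$ and $q = q_{d-t}$. Then $q^{t+1} \leq \det \Lambda \leq P_0^d$, which gives the bound on $q$.

Now divide the inner product by $q$. This multiplies the dual lattice by $q$, so $(\Lambda + \Lambda^{\vee})/\Lambda$ is now generated by $t$ elements. The lattice $\Lambda \cap \Lambda^{\vee}$ is integral and contains $q\Lambda$. Its even sublattice $M_0$ has index at most $2$, so $M_0 \supseteq 2q\Lambda$, and $M_0^{\vee}/\Lambda$ is generated by $t+1$ elements. Let $M$ be maximal among even lattices between $M_0$ and $\Lambda$, and put $A_1 = (M^{\vee} \cap \Lambda)/M$. Then $A_M/A_1$ embeds in $M_0^{\vee}/\Lambda$.

By maximality, no nonzero $x \in A_1$ has $Q(x) \in 2\Z$. For a prime $p$, the map $x \mapsto pQ(x)$ is a homomorphism $A_1[p] \to \Z/2\Z$. On its kernel, $pQ(x)/2$ is an anisotropic quadratic form over $\Z/p\Z$, so the kernel has dimension at most $2$. Hence $A_1$ is generated by three elements, and $\ell(M) \leq t + 4 \leq \eta$.
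\end{proof}

\section{Proof of Theorem~\ref{main} and Theorem~\ref{asymp}}
\label{mainsec}

We first count representations of marked lattices, and then reduce both theorems to this count.

Let $L$ be an even lattice of rank $d$, and let $P \geq \max(d, \lambda(L))$. Then $\det L \leq P^d$ and $\min L^{\vee} \geq 1/P$. Set
\[
  W = P^{7/\epsilon}, \qquad H = P^{C_0}, \qquad B = H^{2 + 16/\epsilon},
\]
where $C_0 \geq 10$ will be chosen in terms of $\epsilon$, and use this $B$ to define $\alpha$. For an $A_L$-marked lattice $N$ of rank $n \leq m+1$, define
\[
  V(N) = \frac{(\det N)^{(d-n-1)/2}}{(\det L)^{n/2}} \prod_{i=0}^{n-1} \omega_{d-i}, \qquad
  U(N) = W^n V(N) \alpha(N)^{\eta}.
\]
Here $V(N)$ is the expected number of representations, and $U(N)$ will be our upper bound.

Suppose that $n \geq 1$. Choose a minimal hyperplane $N'$, and write
\[
  h = h(N), \qquad k = d - n + 1, \qquad R' = R_L^*(N'), \qquad U' = U(N').
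\]
By \eqref{standing}, we have $k - n > 2\epsilon d$. Assume for the moment that $R' > 0$, and let $A$ be given by Lemma~\ref{complement}. A sum over $K$ will mean a sum over the $R'$ primitive representations $X'$, with $K = K(X')$. Each $K$ has rank $k$ and is primitive in $L$. So \eqref{mink}, \eqref{hyper} and \eqref{iota} give
\begin{equation}
\label{Abounds}
  |A| \leq P^d d^{2n} h^{n-1}, \qquad |A[c]| \leq P^d c^{n-1}.
\end{equation}
In particular, $\iota_K(c) \geq c^{\epsilon d}$ for $c \geq P^{1/\epsilon}$. Hence $Z(K) \leq P^{3/\epsilon} + 1$ and $Z(K)^2 \leq W/2$. If $S$ is an $A$-marked lattice of rank $j$, then
\begin{equation}
\label{Vratio}
  \frac{V(N_S)}{V(N')} = \frac{(\det S)^{(k-j-1)/2}}{|A|^{j/2}} \prod_{i=0}^{j-1} \omega_{k-i}.
\end{equation}
Define
\[
  F_s(z) = \sum_K \theta_{K,s}(z) = R' \mathbf{1}_{s=0} + \sum_{u > 0} b(s,u) e^{\pi i u z}.
\]
By Lemma~\ref{complement}, we have $b^*(s,u) = R_L^*(N_S)$, where $S$ is generated by a vector with norm $u$ and marking $s$. In particular, $R_L^*(N) = b^*(s_0,h)$, where $s_0$ is the marking of a generator of $N/N'$. Put $\sigma_N = \sigma(s_0,h)$, so that $|\sigma_N| \leq W/2$ by \eqref{sigma}. The error we must estimate is
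\[
  \cE(N) = \left| R_L^*(N) - \sigma_N \frac{V(N)}{V(N')} R' \right| = |b^*(s_0,h) - R' e^*(s_0,h)|.
\]
If $R' = 0$, then $R_L^*(N) = 0$ too. In that case we use the first expression to define $\cE(N)$, and it vanishes whatever value is given to $\sigma_N$.

\begin{prop}
\label{induction}
Let $\beta_0 = \epsilon^3 d/24$. If $C_0$ is large enough, then the following hold for every marked lattice $N$ of rank $n \leq m+1$.
\begin{enumerate}
\item[(a)] We have $R_L^*(N) \leq P^d (1 + h(N)) U(N)$.
\item[(b)] If $n \leq m$, then $R_L^*(N) \leq U(N)$.
\item[(c)] If $n \leq m$ and $h(N) \geq H$, then $\cE(N) \leq h(N)^{-\beta_0} U(N)$.
\end{enumerate}
\end{prop}
\begin{proof}
We use induction on $\Phi(N) = P^{4n} \det N$. This is legitimate because $(\det L)^n \det N$ is a positive integer, so $\Phi$ takes finitely many values below any bound. For $n = 0$ we have $R_L^*(N) = U(N) = 1$. We may therefore assume that $n \geq 1$ and $R' > 0$.

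\medskip
{\bf Step 1}: The case $h < H$. We show that $R_L^*(N) \leq U(N)$. We may assume that $N$ has a representation. Then $\min N \geq 1/P$, so $h \geq P^{-3}$ by \eqref{mink}. Thus $\Phi(N') < \Phi(N)$, and (b) gives $R' \leq U'$. The points of a coset of $K$ are at least $\sqrt{2}$ apart, so comparing volumes gives
\[
  R_L^*(N) \leq (1 + \sqrt{2h})^k R' \leq H^d U'.
\]
On the other hand, $|A| \leq H^d$ by \eqref{Abounds}, and $\omega_k h^{k/2-1} \geq P^{-2d} \geq H^{-d/2}$. Since $\lambda(N) \leq H^2$, Lemma~\ref{height} and \eqref{Vratio} give
\[
  U(N)/U' \geq H^{-d} (B/H^2)^{\eta} = H^d,
\]
as required.

\medskip
For the rest of the proof, $h \geq H$. Again $R' \leq U'$ by induction. We write $x \lesssim x'$ if $x \leq (P^d h)^{O(1)} x'$, where \emph{the implied constant does not depend on $C_0$}. Put
\[
  \cV = \frac{h^{k/2}}{|A|^{1/2}}, \qquad \kappa = \max\left(1, \frac{B}{d^2 h}\right)^{\eta}, \qquad Y = \kappa \cV U'.
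\]
The parameter $B$ will enter our estimates only through $\kappa$. From \eqref{Abounds}, \eqref{Vratio} and Lemma~\ref{height} we get
\begin{equation}
\label{sizes}
  \cV^{-1} \lesssim h^{-\epsilon d}, \qquad Y \leq d^{d/2} h\, U(N).
\end{equation}
We also put $\nu = k/2 - 1 - \eta$ and $\Omega = h^{\epsilon/6}$. Since $d$ and $C_0$ are large,
\begin{equation}
\label{params}
  2\nu - n \geq \epsilon d + 4, \qquad \Omega \geq 2d \log h, \qquad 2\Omega^2 < h.
\end{equation}

{\bf Step 2}: Vectors of norm less than $h$. Let $S$ have rank one and determinant $u < h$. Then $\Phi(N_S) < \Phi(N)$, and $h(N_S) \leq 4h/3$ by \eqref{hext} and \eqref{hyper}. Also $\alpha(S)^{\eta} \leq \kappa (d^2h/u)^{\eta}$. Applying (a) to $N_S$, and using \eqref{Vratio} and Lemma~\ref{height}, we find that $b^*(s,u) \lesssim Y (u/h)^{\nu}$. The same bound holds for $b(s,u)$, because $\sum_j |A[j]| j^{-2\nu} \lesssim 1$. Each $s$ allows at most $h$ values of $u$ below $h$, so
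\begin{equation}
\label{rankone}
  \sum_{0 < u \leq x} b(s,u) \lesssim Y (x/h)^{\nu} \qquad (0 < x < h).
\end{equation}
Let $\psi(K)$ be the number of $w \in K^{\vee}$ with $0 < Q(w) \leq \Omega^3/h$. We sum \eqref{rankone} over $s$ and use $|A| \cV = h^k/\cV$. This gives
\begin{equation}
\label{short}
  \sum_K \psi(K) \lesssim \kappa U' \cV^{-1} h^{k - 2\nu} \Omega^{3\nu} \lesssim \kappa U' h^{-\epsilon d/2},
\end{equation}
since $k - 2\nu = 2 + \epsilon d/4$ and $\Omega^{3\nu} \leq h^{\epsilon d/4}$.

\medskip
{\bf Step 3}: The major arcs, and the proof of (a). Let $z = \xi + i/h$ with $0 \leq \xi \leq 1$. For a reduced fraction $a/c$, put
\[
  \tau(a/c) = h|cz - a| = \sqrt{c^2 + h^2 (c\xi - a)^2}.
\]
At most $3t^2$ fractions have $\tau \leq t$. At most one has $\tau \leq \Omega$, since two such fractions would satisfy $|ac' - a'c| \leq 2\Omega^2/h < 1$.

Suppose that $\tau(a/c) \leq \Omega$. By \eqref{poisson},
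\[
  |\theta_{K,s}(z) - g_{s,a/c}(z)| \leq \cV \sum_{0 \ne w \in K^{\vee}} e^{-\pi h Q(w)/\Omega^2}.
\]
By \eqref{gauss} and $\Omega \geq 2k$, the terms of this sum with $Q(w) > \Omega^3/h$ total at most
\[
  e^{-\pi\Omega/2} \sum_{w \in K^{\vee}} e^{-\pi h Q(w)/(2\Omega^2)} \leq 2 e^{-\pi\Omega/2} (1 + \psi(K)).
\]
The whole sum is therefore at most $2\psi(K) + h^{-d}$. The function $g_{s,a/c}$ is the same for every $K$, so \eqref{short} gives
\begin{equation}
\label{major}
  |F_s(z) - R' g_{s,a/c}(z)| \lesssim Y h^{-\epsilon d/2}.
\end{equation}
In particular, the left side is at most $Y$ when $d$ and $C_0$ are large. Take $\xi = 0$ and $a/c = 0$, so that $g_{s,a/c}(z) = \cV$. By \eqref{sizes},
\[
  R_L^*(N) \leq e^{\pi} F_{s_0}(i/h) \leq 2 e^{\pi} Y \leq P^d h\, U(N).
\]
This proves (a). From now on, $n \leq m$.

\medskip
{\bf Step 4}: The minor arcs. Suppose that $\tau(a/c) > \Omega$ for all $a/c$. In $|\theta_{K,s}(z)|^2$, write the two variables of summation as $x \pm v/2$ with $v \in K$, and apply Poisson summation in $x$. We obtain
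\begin{align*}
  |\theta_{K,s}(z)|^2 &= \sum_{v \in K} e^{-\pi Q(v)/(2h)} \sum_{x \in s + v/2} e^{-2\pi Q(x)/h + 2\pi i \xi \langle x,v \rangle}\\
  &\leq 2^{-k/2} \cV \sum_{v \in K} \sum_{w \in K^{\vee}} e^{-\frac{\pi}{2} \left(Q(v)/h + h Q(w - \xi v)\right)}.
\end{align*}
By \eqref{gauss} in rank $2k$, this is at most $\cV\, \#\cP(K)$, where
\[
  \cP(K) = \{ (v,w) \in K \times K^{\vee} : Q(v)/h + h Q(w - \xi v) \leq 4k \}.
\]
We divide the pairs into three types, and sum the count of each over $K$.

The pairs with $v = 0$ number at most $1 + \psi(K)$. They contribute $\lesssim \kappa U'$.

Next, suppose that $v \ne 0$ and that $v$ and $w$ are linearly dependent. Then $(v,w) = (cw_0, aw_0)$ for a reduced fraction $a/c$ and a nonzero $w_0 \in K^{\vee}$. The class of $w_0$ lies in $A[c]$, and $Q(w_0) \leq 4kh/\tau(a/c)^2 < h$. By \eqref{Abounds}, \eqref{params} and \eqref{rankone}, and since $c \leq \tau(a/c)$, these pairs contribute
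\[
  \lesssim Y \sum_{a/c} \tau(a/c)^{n - 2\nu} \lesssim Y \Omega^{-\epsilon d}.
\]

Finally, an independent pair is a representation of an $A$-marked lattice $S_0$ of rank two with a given basis. We have
\[
  \det S_0 \leq Q(v) Q(w - \xi v) \leq 4k^2, \qquad Q(v), Q(w) \leq 16kh.
\]
There are $\lesssim |A|$ possibilities for $S_0$: the class of $v$ is zero, $Q(v)$ and $\langle v,w \rangle$ are integers, and the class of $w$ determines $Q(w)$ modulo $2$. For each of them we use \eqref{saturate}. There are at most $I^2$ overlattices $S$ of index $I$, and by \eqref{Abounds} each has at most $|\Hom(S/S_0,A)| \leq P^{2d} I^{n-1}$ markings extending that of $S_0$.

The lattice $N_S$ has rank $n + 1 \leq m+1$, and
\[
  \Phi(N_S)/\Phi(N) = P^4 \det S/h < 1, \qquad h(N_S) \leq 16kh.
\]
So (a) applies to it. Since $\min S \geq \det S/(16kh)$, we have $\alpha(S) \leq \max(B,d^2h)^2/\det S$. Using \eqref{Vratio} and $\det S \leq 4k^2/I^2$, we get
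\[
  \sum_K R_K^*(S) = R_L^*(N_S) \lesssim \frac{\kappa^2 U' h^{2\eta}}{|A|} (\det S)^{\frac{k-3}{2} - \eta} \lesssim \frac{\kappa^2 U' h^{2\eta}}{|A|} I^{1 - 2\nu}.
\]
The sum $\sum_I I^{n+2-2\nu}$ is bounded by \eqref{params}, so the independent pairs contribute $\lesssim \kappa^2 U' h^{2\eta}$.

By \eqref{sizes}, we have $\kappa^2 U' h^{2\eta} \lesssim \kappa Y h^{-3\epsilon d/4}$. The three types together therefore give $\sum_K \#\cP(K) \lesssim \kappa Y \Omega^{-\epsilon d}$. The Cauchy-Schwarz inequality now yields
\begin{equation}
\label{minor}
  |F_s(z)|^2 \leq R' \cV \sum_K \#\cP(K) \lesssim Y^2 \Omega^{-\epsilon d}.
\end{equation}

{\bf Step 5}: The proof of (c) and (b). By \eqref{Abounds},
\[
  |g_{s,a/c}(z)| \leq \cV |A[c]|^{1/2} \tau(a/c)^{-k/2} \lesssim \cV \tau(a/c)^{-\epsilon d}.
\]
So the constant term of $E_s(z)$ and the terms with $\tau > \Omega$ total $\lesssim \cV \Omega^{-\epsilon d/2}$. Combining this with \eqref{major} or \eqref{minor}, we find that $|F_s(z) - R' E_s(z)| \lesssim Y \Omega^{-\epsilon d/2}$ for all $s$ and all $\xi \in [0,1]$. Integrating against $e^{-\pi i u z}$ gives
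\begin{equation}
\label{coeff}
  |b(s,u) - R' e(s,u)| \lesssim Y \Omega^{-\epsilon d/2} \qquad (0 < u \leq h).
\end{equation}

Expand $\cE(N)$ by \eqref{mobius}, and put $J = \Omega^{\epsilon/2}$. For $j \leq J$ we use \eqref{coeff}. For $j > J$, both $b(s',h/j^2)$ and $R'|e(s',h/j^2)|$ are $\lesssim Y j^{-2\nu}$, by \eqref{rankone} and the bound on $Z(K)$. With \eqref{Abounds} and \eqref{sizes}, this gives
\[
  \cE(N) \lesssim Y \left( J^{d/2} \Omega^{-\epsilon d/2} + J^{-\epsilon d} \right) \lesssim h^{-2\beta_0} U(N).
\]
The suppressed factor $(P^d h)^{O(1)}$ is at most $h^{\beta_0}$ when $d$ and $C_0$ are large. This proves (c). Since $|\sigma_N| \leq W/2$ and $\alpha(N') \leq \alpha(N)$, we conclude that
\[
  R_L^*(N) \leq \tfrac{1}{2} U(N) + \cE(N) \leq U(N).
\]
This proves (b) and completes the induction.
\end{proof}

We now fix $C_0$, so that $H$ and $B$ are $P^{O(1)}$. Put
\[
  \beta = \max\left(\beta_0, \frac{d - 3m - 1}{4}\right).
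\]

\begin{cor}
\label{onestep}
If $1 \leq n \leq m$, then $\cE(N) \leq P^{O(d)} h^{-\beta} U(N)$.
\end{cor}
\begin{proof}
Part (b) gives $\cE(N) \leq 2U(N)$, which suffices when $h < H$. When $h \geq H$ and $\beta = \beta_0$, we use part (c). So assume that $h \geq H$, $R' > 0$ and $\beta = (d-3m-1)/4 > 0$. Then $\sum_j |A[j]| j^{-k/2} \leq 2P^d$ by \eqref{Abounds}.

For $u \leq 2k$, part (b), \eqref{Vratio} and Lemma~\ref{height} give
\[
  b^*(s,u) \leq P^{O(d)} U' |A|^{-1/2} u^{k/4},
\]
because $k/2 - 1 - \eta \geq k/4$. A bound of the same shape follows for $b(s,u)$, and it holds for $R'|e(s,u)|$ as well. Lemma~\ref{hecke}, applied to a multiple of $F_s - R'E_s$, shows that
\[
  |b(s,u) - R'e(s,u)| \leq P^{O(d)} U' u^{k/4}
\]
for all $u$. By \eqref{mobius}, \eqref{Abounds} and \eqref{Vratio},
\[
  \cE(N) \leq P^{O(d)} U' h^{k/4} \leq P^{O(d)} U(N) h^{1 - \frac{k}{4} + \frac{n-1}{2}}.
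\]
The last exponent is $-(d - 3n - 1)/4 \leq -\beta$.
\end{proof}

We iterate this estimate and add in the imprimitive representations.

\begin{prop}
\label{cosets}
Let $L \subseteq M$ be even lattices of rank $d$ with $\ell(M) \leq \eta$, and let $P \geq \max(d,\lambda(L))$. Let $(T,\gamma)$ be an $A_L$-marked lattice of rank $m$ such that
\begin{equation}
\label{cutout}
  L = \{ x \in M : \langle x, \gamma t \rangle \equiv 0 \pmod{\Z} \text{ for all } t \in T \}.
\end{equation}
There is a constant $C_1 = C_1(\epsilon)$ so that the following hold if $\min T \geq P^{C_1}$.
\begin{enumerate}
\item We have $R_L(T) \geq 2^{-m-1} V(T) > 0$.
\item Let $\tilde{L}$ be an even lattice of rank $d$ with $\lambda(\tilde{L}) \leq P$, whose discriminant form is identified with $A_L$. Then
\[
  |R_L(T) - R_{\tilde{L}}(T)| \leq P^{O(d)} (\min T)^{-\beta} R_L(T).
\]
\end{enumerate}
\end{prop}
\begin{proof}
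For a marked lattice $N$ of rank $m$, choose $0 = N_0 \subset \cdots \subset N_m = N$, with each $N_{i-1}$ a minimal hyperplane of $N_i$. Put $x_i = R_L^*(N_i)/V(N_i)$, so that $x_0 = 1$. Since $h(N_i) \geq \min N/d^2$ and $\alpha(N_i) \leq \alpha(N)$, Corollary~\ref{onestep} gives
\begin{equation}
\label{chain}
  |x_i - \sigma_{N_i} x_{i-1}| \leq P^{O(d)} (\min N)^{-\beta} \alpha(N)^{\eta}.
\end{equation}

To prove (1), take $N = T$. If $C_1$ is large, then $\alpha(T) = 1$ and the right side of \eqref{chain} is at most $2^{-m-2}$. Let $X'$ be a primitive representation of $N_{i-1}$, and extend it to a homomorphism $X : T \to L^{\vee}$ lifting $\gamma$. By \eqref{cutout}, the lattice $K = K(X')$ contains $M \cap X(T)^{\perp}$, which is primitive of corank at most $m$ in $M$. Therefore \eqref{iota} gives
\[
  \iota_K(c) \geq c^{d - \eta - 2m} \geq c^{\epsilon d}
\]
for every $c$. As $d$ is large, we get $Z(K) \leq 6/5$, and so $|\sigma_{N_i}| \geq 1/2$ by \eqref{sigma}. Hence $x_i \geq x_{i-1}/2 - 2^{-m-2}$, and this is trivially true if no $X'$ exists. It follows that $x_m \geq 2^{-m-1}$.

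For (2), note that $V$ and the numbers $\sigma_{N_i}$ depend on $L$ only through $d$ and $A_L$, and that $\sigma_{N_i}$ may be chosen freely when $x_{i-1} = 0$. So \eqref{chain} holds for $L$ and $\tilde{L}$ with the same $\sigma_{N_i}$, all of absolute value at most $W$. Subtracting and iterating gives
\begin{equation}
\label{compare}
  |R_L^*(N) - R_{\tilde{L}}^*(N)| \leq P^{O(d)} (\min N)^{-\beta} \alpha(N)^{\eta} V(N).
\end{equation}

We claim that $T$ has at most $I^{m+\eta}$ marked overlattices $(N,\gamma_N)$ of index $I$. Let $A_0 = M^{\vee}/L$, whose annihilator in $A_L$ is $M/L$. Condition \eqref{cutout} says that $(M/L) \cap \gamma(T)^{\perp} = 0$. This has two consequences: $A_0 + \gamma(T) = A_L$, and $A_0 \cap \gamma(T)^{\perp}$ embeds in $A_M$. Put $N^{\circ} = \gamma_N^{-1}(A_0)$. By the first consequence, $N = N^{\circ} + T$, and $N^{\circ}$ contains the fixed lattice $\gamma^{-1}(A_0)$ with index $I$. So there are at most $I^m$ choices for $N^{\circ}$, and each determines $N$. Two markings of $N$ that extend $\gamma$ and have the same $N^{\circ}$ differ by a homomorphism $N/T \to A_0$. Its image is orthogonal to $\gamma(T)$, because markings preserve inner products modulo $\Z$. By the second consequence there are at most $I^{\ell(M)}$ such homomorphisms. This proves the claim.

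For each such $N$ we have
\[
  V(N) = I^{-(d-m-1)} V(T), \qquad \min N \geq I^{-2} \min T, \qquad \alpha(N) \leq I^2.
\]
So \eqref{saturate} and \eqref{compare} give
\[
  |R_L(T) - R_{\tilde{L}}(T)| \leq P^{O(d)} (\min T)^{-\beta} V(T) \sum_{I=1}^{\infty} I^{-(d-2m-1) + 2\beta + 3\eta}.
\]
Since $4\beta \leq d - 2m - 1$, the exponent of $I$ is at most $-\epsilon d + 3\eta \leq -2$. Now (2) follows from (1).
\end{proof}

In the two proofs below, we choose $\epsilon \leq 1/10$ with $1/(2+\delta) \leq 1/2 - 2\epsilon$. If $C$ is large, the hypothesis $d \geq (2+\delta)m + C$ implies that $d$ is large and that $m + 1 \leq (1/2 - 2\epsilon)d$.

\begin{proof}[Proof of Theorem~\ref{asymp}]
Let $\tilde{\Lambda}$ be in the genus of $\Lambda$. Norms in $\Lambda^{\vee}$ and $\tilde{\Lambda}^{\vee}$ lie in $D_0^{-1}\Z$, so \eqref{mink} shows that $\lambda(\Lambda)$ and $\lambda(\tilde{\Lambda})$ are at most $P_0 = d^2 D_0$. Take $q$ and $M$ from Lemma~\ref{sublattice}, divide the inner products of $\Lambda$, $\tilde{\Lambda}$ and $T$ by $q$, and put $P = 4qP_0$.

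For $X \in \Hom(T,\Lambda)$, let
\[
  L_X = \{ x \in M : \langle x, X(T) \rangle \subseteq \Z \}.
\]
This lattice contains $2q\Lambda$, so $\lambda(L_X) \leq P$. It does not change when an element of $\Hom(T,M)$ is added to $X$. The sets $X + \Hom(T,L_X)$ therefore partition $\Hom(T,\Lambda)$ into finitely many classes. Each class determines $L = L_X$ and a homomorphism $\gamma : T \to A_L$, the reduction of $X$, and these satisfy \eqref{cutout}. The class consists of all lifts of $\gamma$ to $L^{\vee}$. It contains $R_L(T)$ isometric embeddings if $\gamma$ is a marking, and none otherwise.

Choose isometries $\Lambda \otimes \Z_p \to \tilde{\Lambda} \otimes \Z_p$ for all $p$. They carry this partition to a partition of $\Hom(T,\tilde{\Lambda})$. They carry each $L$ to an even lattice $\tilde{L} \supseteq 2q\tilde{\Lambda}$, and identify $A_L$ with $A_{\tilde{L}}$ compatibly with the maps $\gamma$. We apply part (2) of Proposition~\ref{cosets} to each class for which $\gamma$ is a marking, and sum. Both $q$ and $P$ are $(dD_0)^{O(1)}$. So in the original scaling we obtain, for $\min T \geq (dD_0)^C$,
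\[
  |r_{\Lambda}(T) - r_{\tilde{\Lambda}}(T)| \leq (dD_0)^{O(d)} (\min T)^{-\beta} r_{\Lambda}(T).
\]
By symmetry, the same holds with $r_{\tilde{\Lambda}}(T)$ on the right. Averaging that inequality over $\tilde{\Lambda}$ gives
\[
  |r_{\Lambda}(T) - \rho_{\Lambda}(T)| \leq (dD_0)^{O(d)} (\min T)^{-\beta} \rho_{\Lambda}(T).
\]
This implies the second bound of the theorem. The first follows for large $C$, because $\beta \geq \epsilon^3 d/24$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We will solve most of the problem inside a sublattice spanned by short vectors. Let $d_1 = \lceil (1-\epsilon)d \rceil$, so that \eqref{standing} holds with $d_1$ in place of $d$. Put $P_0 = \max(d, \lambda_{d_1}(\Lambda))$, and let $\Lambda_1 \subseteq \Lambda$ be spanned by $d_1$ independent vectors of norm at most $P_0$. Apply Lemma~\ref{sublattice} to $\Lambda_1$ to get $q$ and $M$, and put $P = 4qP_0$. We first show that $T$ is represented if
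\begin{equation}
\label{enough}
  \min T \geq 2 q^2 d^6 \lambda(\Lambda) + 2q P^{C_1}.
\end{equation}

Approximate the local representations at the primes dividing $2q$. This gives $X_0 \in \Hom(T,\Lambda)$ with
\begin{equation}
\label{congruence}
  Q(X_0 t) \equiv Q(t) \pmod{2q} \qquad (t \in T).
\end{equation}
We may alter $X_0$ by any element of $2q\,\Hom(T,\Lambda)$. Choose $d$ independent vectors $v_i \in \Lambda$ of norm at most $\lambda(\Lambda)$. By \eqref{mink}, we can also choose $m$ independent vectors $\phi_j \in T^{\vee}$ of norm at most $m^2/\min T$. Then we can arrange that $X_0 t = \sum c_{ij} \langle \phi_j,t \rangle v_i$ with $|c_{ij}| \leq q$. By \eqref{enough},
\[
  Q(X_0 t) \leq \frac{q^2 d^6 \lambda(\Lambda)}{\min T} Q(t) \leq \tfrac{1}{2} Q(t).
\]

Now divide all inner products by $q$. Write $X_0 = X_1 + X_2$, where $X_1$ is the orthogonal projection of $X_0$ to $\Lambda_1 \otimes \R$. Let $T_1$ be the group $T$ with the norm $Q(t) - Q(X_2 t)$. It is positive definite, and $\min T_1 \geq P^{C_1}$ by \eqref{enough}. Let
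\[
  L = \{ x \in M : \langle x, X_0(T) \rangle \subseteq \Z \}.
\]
Then $L \supseteq 2q\Lambda_1$, so $\lambda(L) \leq P$, and $X_1(T) \subseteq L^{\vee}$. By \eqref{congruence}, the reduction of $X_1$ modulo $L$ is a marking of $T_1$, and it satisfies \eqref{cutout}. Part (1) of Proposition~\ref{cosets} provides $X_3 \in \Hom(T,L)$ with
\[
  Q(X_1 t + X_3 t) = Q(t) - Q(X_2 t) \qquad (t \in T).
\]
Thus $X_0 + X_3 : T \to \Lambda$ is an isometric embedding.

It remains to estimate the right side of \eqref{enough}, in the original scaling. It is at most $P_0^{C_2} \lambda(\Lambda)$ for some $C_2 = C_2(\epsilon)$. Let $\Lambda'$ be a minimal hyperplane of $\Lambda$, and let $D' = \det \Lambda' \geq 1$. We have $\lambda_i(\Lambda') \geq \lambda_i(\Lambda) \geq 1$, so \eqref{mink} and \eqref{hyper} give
\[
  \lambda(\Lambda) \leq d^2 D/D', \qquad \lambda_{d_1}(\Lambda)^{d - d_1} \leq d^d D'.
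\]
Since $d - d_1 \geq \epsilon d/2$, it follows that $P_0 \leq d^{2/\epsilon} D'^{\,2/(\epsilon d)}$. If $d \geq 2C_2/\epsilon$, we conclude that
\[
  P_0^{C_2} \lambda(\Lambda) \leq d^{2 + 2C_2/\epsilon} D.
\]
So \eqref{enough} holds when $\min T \geq d^C D$ and $C$ is large.
\end{proof}

\section{Final remarks}
\label{finalsec}

The dependence on $D$ in Theorem~\ref{main} cannot be improved, for any $m$. Let $d \equiv 1 \pmod{8}$ with $d > 2m$, let $D \geq 3$ be odd, and take
\[
  \Lambda = E_8^{(d-1)/8} \perp \langle D \rangle.
\]
Let $T$ be given by the form $(D-2)(x_1^2 + \cdots + x_m^2)$. Subtracting $D(x_1 + \cdots + x_m)^2$ leaves an even form, and every even form in $m$ variables is represented by $m$ hyperbolic planes. Over each $\Z_p$, the lattice $E_8$ is a sum of four hyperbolic planes, so $T$ is locally represented. It is not represented, since every vector of odd norm in $\Lambda$ has norm at least $D$. Here $\min T = D - 2$.

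A power of $d$ is needed even for sums of squares, as one sees by considering the dual lattice in the manner of Conway and Sloane \cite{CS}. By the Conway-Thompson theorem (\cite{MH}, Chapter II), for large $m$ there is a unimodular lattice of rank $m$ with minimum $a \gg m$. Multiply its inner product by $a - 1$ to obtain $T$. Then $\min T \gg m^2$ and $\min T^{\vee} > 1$. The coordinates of an isometric embedding $T \to \Z^d$ would be elements of $T^{\vee}$ of norm at most $1$, so no embedding exists. Taking $d$ proportional to $m$ shows that the exponent of $d$ in Theorem~\ref{main} is at least $2$. Our proof gives a far larger exponent, and we do not know the true one.

Finally, the ratio $d/m = 2$ is the limit of our method. When $T = nI_m$, a representation of a minimal hyperplane has on the order of $n^{(d-2m)/2}$ extensions on average, up to factors depending on $d$. For $d < 2m$ we therefore expect most such representations not to extend, and the use of Cauchy-Schwarz in \eqref{minor} loses too much. In view of \cite{ELMW}, one may ask whether a threshold polynomial in $d$ and $D$ holds for primitive representations as soon as $d \geq (1+\delta)m + C$.

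\begin{thebibliography}{99}

\bibitem{Ban} W. Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. \textbf{296} (1993), 625--635.

\bibitem{BCIL} C. N. Beli, W. K. Chan, M. I. Icaza, and J. Liu, \emph{On a Waring's problem for integral quadratic and Hermitian forms}, Trans. Amer. Math. Soc. \textbf{371} (2019), 5505--5527.

\bibitem{BD} T. D. Browning and R. Dietmann, \emph{On the representation of integers by quadratic forms}, Proc. Lond. Math. Soc. \textbf{96} (2008), 389--416.

\bibitem{BK} J. H. Bruinier and M. Kuss, \emph{Eisenstein series attached to lattices and modular forms on orthogonal groups}, Manuscripta Math. \textbf{106} (2001), 443--459.

\bibitem{CI} W. K. Chan and M. I. Icaza, \emph{Effective results on representations of quadratic forms}, Contemp. Math. \textbf{344} (2004), 73--83.

\bibitem{CI2} W. K. Chan and M. I. Icaza, \emph{Hermite reduction and a Waring's problem for integral quadratic forms over number fields}, arXiv:2007.06454.

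\bibitem{CS} J. H. Conway and N. J. A. Sloane, \emph{Low-dimensional lattices V. Integral coordinates for integral lattices}, Proc. Roy. Soc. London Ser. A \textbf{426} (1989), 211--232.

\bibitem{DH} R. Dietmann and M. Harvey, \emph{On the representation of quadratic forms by quadratic forms}, arXiv:1301.6772.

\bibitem{EZ} M. Eichler and D. Zagier, \emph{The theory of Jacobi forms}, Birkh\"auser, 1985.

\bibitem{ELMW} M. Einsiedler, E. Lindenstrauss, A. Mohammadi, and A. Wieser, \emph{Effective equidistribution of semisimple adelic periods and representations of quadratic forms}, arXiv:2503.21068.

\bibitem{EV} J. S. Ellenberg and A. Venkatesh, \emph{Local-global principles for representations of quadratic forms}, Invent. Math. \textbf{171} (2008), 257--279.

\bibitem{EMM} A. Eskin, G. Margulis, and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998), 93--141.

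\bibitem{Gotze} F. G\"otze, \emph{Lattice point problems and values of quadratic forms}, Invent. Math. \textbf{157} (2004), 195--226.

\bibitem{HI} J. S. Hsia and M. I. Icaza, \emph{Effective version of Tartakowsky's theorem}, Acta Arith. \textbf{89} (1999), 235--253.

\bibitem{HKK} J. S. Hsia, Y. Kitaoka, and M. Kneser, \emph{Representations of positive definite quadratic forms}, J. Reine Angew. Math. \textbf{301} (1978), 132--141.

\bibitem{JR} P. Jenkins and J. Rouse, \emph{Bounds for coefficients of cusp forms and extremal lattices}, Bull. Lond. Math. Soc. \textbf{43} (2011), 927--938.

\bibitem{Kit} Y. Kitaoka, \emph{Lectures on Siegel modular forms and representation by quadratic forms}, Tata Institute of Fundamental Research, 1986.

\bibitem{MH} J. Milnor and D. Husemoller, \emph{Symmetric bilinear forms}, Springer, 1973.

\bibitem{Nik} V. V. Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. \textbf{14} (1980), 103--167.

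\bibitem{Rag} S. Raghavan, \emph{Modular forms of degree $n$ and representation by quadratic forms}, Ann. of Math. \textbf{70} (1959), 446--477.

\bibitem{Rouse} J. Rouse, \emph{Explicit bounds for sums of squares}, Math. Res. Lett. \textbf{19} (2012), 359--376.

\bibitem{Sar} N. T. Sardari, \emph{The Siegel variance formula for quadratic forms}, arXiv:1904.08041.

\bibitem{Siegel} C. L. Siegel, \emph{\"Uber die analytische Theorie der quadratischen Formen}, Ann. of Math. \textbf{36} (1935), 527--606.

\bibitem{Watson} G. L. Watson, \emph{Quadratic Diophantine equations}, Philos. Trans. Roy. Soc. London Ser. A \textbf{253} (1960), 227--254.

\end{thebibliography}

\end{document}
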